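\documentclass{amsart}
\usepackage{amssymb}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{subsection}

\def\mc{\mathcal}
\def\mb{\mathbb}
\def\G{\mathbf{G}}
\def\R{\mathbf{R}}
\def\spl{\mathfrak{sp}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\PGSp}{PGSp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
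\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Equicharacteristic cohomology of random twists]{Equicharacteristic cohomology of random twists and the $p$-rank of a random hyperelliptic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In characteristic $p$, local data do not determine the Euler characteristic of an \'etale $\mb{F}_p$-sheaf on a curve. They give only a lower bound, due to Pink and Miller. We prove that over any finite field of characteristic $p\geq 5$, and for any constructible $\mb{F}_p$-sheaf on the projective line, the excess over this bound has a limiting distribution in the family of quadratic twists. For the constant sheaf we compute the limit. This determines the distribution of the $p$-rank of a random hyperelliptic curve of large genus, answering a question of Cais, Ellenberg and Zureick-Brown.

The proof attaches to each twist an adelic point of a group of automorphisms of $K^{1/p^n}/K$, where $K$ is the function field, and shows that these points equidistribute.
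\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview of paper}

The subject of this paper is the size of \'etale cohomology with $\mb{F}_p$-coefficients in characteristic $p$. For coefficients prime to $p$, the Grothendieck--Ogg--Shafarevich formula computes the Euler characteristic of a sheaf on a curve from its rank and ramification. For $\mb{F}_p$-coefficients there is no such formula. Extending work of Pink \cite{pink}, Miller \cite{miller} proved instead that
\begin{equation}\label{millerbound}
\chi(Y,N)\;\geq\; r\,\chi(Y,\mc{O}_Y)-\sum_{y}\mathfrak{C}\bigl(N_{(y)}\bigr)
\end{equation}
for a constructible $\mb{F}_p$-sheaf $N$ of rank $r$, without punctual sections, on a smooth projective curve $Y$. The local term $\mathfrak{C}$ is his minimal root index. Call the difference of the two sides the \emph{defect} of $N$. Miller observed that the defect seems to vanish generically, and asked for a precise statement.

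We take up this question over a fixed finite field $k=\mb{F}_q$, as the ramification grows. For a squarefree $f\in k[x]$ of degree $d$, let $\pi\colon Y_f\to\mb{P}^1$ be the curve $y^2=f(x)$, of genus $g=\lfloor (d-1)/2\rfloor$. Write $\pi_*\mb{F}_p=\mb{F}_p\oplus L_f$. The right side of (\ref{millerbound}) for $L_f$ is $-g$, so its defect is
\[
\delta(f)=g-(\text{the $p$-rank of }Y_f).
\]
The generic hyperelliptic curve has $\delta=0$ (see \cite{glasspries}). But the locus $\delta>0$ is a hypersurface whose degree grows with $g$, so this says nothing about a typical $f$ over a fixed field.

Cais, Ellenberg and Zureick-Brown \cite{cezb} asked whether the $p$-rank, the $a$-number and other $p$-adic invariants of $Y_f$ have limiting distributions as $g\to\infty$. They built a model from random Dieudonn\'e modules and found that their data disagreed with it. For $p=3$, Garton, Thunder and Weir \cite{gtw} computed the distribution of the $a$-number over cubefree $f$. Their method uses the fact that the Cartier operator is then linear in $f$. Sankar \cite{sankar} treated ordinariness for Artin--Schreier curves, and for superelliptic curves in characteristic $2$. I know of no limit law in the literature for the $p$-rank of hyperelliptic curves in odd characteristic.

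Our first theorem is a Grothendieck--Ogg--Shafarevich formula that holds in distribution. It places no condition on the rank or the wild ramification of the sheaf, or on the size of $q$.

\begin{theorem}\label{mainA}
Let $k$ be a finite field of characteristic $p\geq5$. Let $N$ be a constructible $\mb{F}_p$-sheaf on $\mb{P}^1_k$ of generic rank $r$, lisse outside a finite set of places $S\ni\infty$. Choose $f$ uniformly among the monic squarefree polynomials of degree $d$ which are prime to the finite places in $S$. As $d\to\infty$ with fixed parity, the integer
\[
\chi\bigl(\mb{P}^1_{\bar k},\,N\otimes L_f\bigr)+rg
\]
converges in distribution to an integer-valued random variable.
\end{theorem}

The right side of (\ref{millerbound}) for $N\otimes L_f$ is $-rg$ plus a constant depending on $N$ and the parity of $d$. So the theorem says that the defect is bounded in probability and has a limit law. The proof expresses that law as an adelic integral.

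For the constant sheaf the law is explicit. Put $m=(p-1)/2$. To integers $\lambda=(\lambda_1\geq\dots\geq\lambda_m\geq0)$ attach the symplectic bundle $E_\lambda=\bigoplus_i\mc{O}(\lambda_i)\oplus\mc{O}(-\lambda_i)$ on $\mb{P}^1_k$, and set
\begin{equation}\label{weights}
w(\lambda)=\frac{|\Sp_{2m}(k)|}{|\Aut E_\lambda|}\,\prod_{i=1}^m(1-q^{1-2i}),
\end{equation}
where automorphisms preserve the form. Choose $\lambda$ with probability $w(\lambda)$, and let $b_1,\dots,b_{2m}$ be the numbers $\pm\lambda_i-1$. Independently, choose Haar-random $2m\times2m$ matrices $A_1,A_2,\dots$ over $x^{-1}k[[x^{-1}]]$. Let $C(\sum c_jx^j)=\sum c_{pj+p-1}^{1/p}x^j$. Define $\Nil_n$ to be the group of tuples $(v_0,\dots,v_{n-1})$ of vectors in $k[x]^{2m}$ such that, for all $j$ and $l$, the $l$th entry of
\[
v_j+\sum_{1\leq i<n-j}C^i(A_iv_{i+j})
\]
has degree at most $b_l$.

\begin{theorem}\label{mainB}
Let $k=\mb{F}_q$ have characteristic $p\geq5$, and choose $f$ uniformly among the monic squarefree polynomials of degree $d\to\infty$.
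\begin{enumerate}
\item The sequence $(\log_q|\Nil_n|)_{n\geq1}$ is almost surely eventually constant. It is the limit in distribution of $(\dim\ker F^n)_{n\geq1}$, where $F$ is the Frobenius on $H^1(Y_f,\mc{O})$.
\item In particular the limits $\pi_c=\lim_d\Pr(\delta(f)=c)$ exist and have sum $1$. With $|\lambda|=\sum\lambda_i$, they satisfy
\[
\sum_{c\geq0}\pi_cz^c\;\equiv\;\sum_\lambda w(\lambda)\,z^{|\lambda|}\prod_{i=1}^{|\lambda|}\frac{1-q^{-i}}{1-q^{-i}z}\pmod{z^{p+1}}.
\]
\end{enumerate}
\end{theorem}

Thus (\ref{millerbound}) is an equality for $L_f$ with limiting probability $\prod_{i=1}^{m}(1-q^{1-2i})$. For $q=5$ this is $0.7936$, the value observed in \cite{cezb}. The Ekedahl--Oort type has a limit law as well (Corollary~\ref{eo}).

The proof starts from the coherent resolution used by Pink and Miller, in which the defect is the dimension of the nilpotent part of Frobenius on $H^1$. The kernel of $F^n$ is the space of sections of a vector bundle whose rank does not depend on $f$. For $n=1$ and constant $N$, this is a twist of Raynaud's symplectic bundle of locally exact forms \cite{raynaud}; for $p=3$ it corresponds to the rank $2$ lattice of \cite{gtw}. For general $n$ the bundle has a non-reductive structure group $\G$, which is the same for all $N$. Multiplying $f$ by a prime performs a Hecke modification at that prime. Our central result, Theorem~\ref{equi}, is that the resulting adelic points of $\G$ equidistribute.

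We detach two prime factors of $f$, following the method of Daboussi and K\'atai \cite{katai}. A spectral gap, proved by Burger's argument for relative property (T) \cite{burger}, shows that a failure of equidistribution would confine certain rational points $\gamma_f$ of $\G$ to very few residue classes modulo many primes. Walsh's inverse sieve \cite{walsh} then puts many $\gamma_f$ on a hypersurface of moderate degree. The main work is to exclude such a hypersurface. An induction on dimension, in the spirit of Larsen and Pink \cite{larsenpink}, produces a subvariety with a large stabilizer. Differential computations then show that this stabilizer is too large.

Section~\ref{modsection} constructs the group and the adelic points. Section~\ref{apriorisection} proves a weak bound for the $a$-number, which keeps these points from going too far into the cusp. Section~\ref{densitysection} excludes the hypersurface, and Section~\ref{equisection} proves equidistribution. The two theorems are proved in Section~\ref{lawsection}, which ends with examples.

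\subsection{Further directions}

The hypothesis $p\geq5$ is used in Proposition~\ref{dense} and Lemma~\ref{gap}, and we do not treat $p=3$. We also do not treat the Newton polygon, the remaining invariant named in the question of \cite{cezb}. It should be governed by a Witt vector analogue of $\G$. Finally, it would be natural to allow a base curve of positive genus and twists of higher order.

\subsection{Notation and conventions}

We fix $k=\mb{F}_q$ of characteristic $p=2m+1\geq5$, and put $K=k(x)$. A place $v$ of $K$ has completion $K_v$ and valuation ring $O_v$, and $\mb{A}$ is the ring of adeles. On $K_\infty$ we write $\deg=-v_\infty$. A \emph{prime} $P$ is a monic irreducible polynomial; its residue field $k_P$ has $|P|$ elements. The \emph{height} of a rational function is the larger of the degrees of its numerator and denominator, and the height of a tuple is the largest height of an entry.

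We fix a finite set of places $S\ni\infty$. The set of monic squarefree polynomials of degree $d$ prime to the finite places in $S$ is $\mc{F}_d$; its size is asymptotic to a positive constant times $q^d$. The $a$-number $a(f)$ is the dimension of the kernel of Frobenius on $H^1(Y_f,\mc{O})$. Implied constants never depend on $d$, on $f$, or on a varying prime.

\section{Frobenius modules on the line}\label{modsection}

From here through Section~\ref{equisection}, an integer $n\geq2$ is fixed.

\subsection{The module $B_n$ and its automorphisms}

Let $B_j=K^{1/p^j}/K$ and $V=B_1$. The $p$th power map $F$ sends $B_{j+1}$ onto $B_j$ with kernel $V$. On $K$ and on each $K_v$, define the Cartier operator by $C(\sum_{i<p}u_i^px^i)=u_{p-1}$. The formula
\[
\langle u,w\rangle=C\bigl(u^p\cdot d(w^p)/dx\bigr)
\]
defines an alternating $K$-bilinear form on $V$, and $\langle u,w\rangle\,dx$ does not depend on the coordinate $x$. For $0<i,j<p$, the value $\langle x^{i/p},x^{j/p}\rangle$ is $j$ if $i+j=p$, and is $0$ otherwise. After rescaling and reordering these basis vectors we identify $V$ with the standard symplectic space $K^{2m}$.

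The elements $x^\alpha$ with $\alpha\in p^{-n}\mb{Z}\cap(0,1)$ form a basis of $B_n$. Let $\pr\colon B_n\to V$ be the projection which kills those with $p\alpha\notin\mb{Z}$. The map $u\mapsto(\pr F^ju)_{0\leq j<n}$ identifies $B_n$ with $V^n$, and $k[x]^{1/p^n}/k[x]$ with $(k[x]^{2m})^n$. Under it $F$ becomes the shift, and a scalar $c$ acts on the $j$th coordinate by $c^{p^j}$.

\begin{definition}
Let $\G(K)$ be the group of $K$-linear automorphisms $\gamma$ of $B_n$ which restrict to a symplectic similitude of $V$, with multiplier $\nu=\nu(\gamma)$, and satisfy $F\gamma=\nu^m\gamma F$.
\end{definition}

Every $p^{-i}$-linear map $K\to K$ has the form $u\mapsto C^i(au)$ for a unique $a$. It preserves $k[x]$ if and only if $a\in k[x]$, and the same holds for $O_P\subset K_P$. Applying this to $\pr\circ\gamma$, we see that the elements of $\G(K)$ are the maps
\begin{equation}\label{action}
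(\gamma v)_j=\nu^{(p^j-1)/2}\sum_{0\leq i<n-j}C^i(a_iv_{i+j}),
\end{equation}
where $a_0\in\GSp_{2m}(K)$ has multiplier $\nu$ and $a_1,\dots,a_{n-1}\in\Mat_{2m}(K)$ are arbitrary. The $l$th matrix of a product $\gamma\gamma'$ is
\begin{equation}\label{product}
\sum_{i+j=l}\nu(\gamma')^{p^j(p^i-1)/2}\,a_i^{(p^j)}a'_j,
\end{equation}
where $a^{(p^j)}$ is the entrywise power. This law defines a smooth connected algebraic group $\G$ over $\mb{F}_p$. Its \emph{coordinates} are $\nu^{-1}$ and the entries of the $a_i$. Formula (\ref{action}) gives an action of $\G(K_v)$ on $B_n\otimes K_v$. The scalars are central in $\G$.

Let $U_i$ be the subgroup where $a_0=1$ and $a_1=\dots=a_{i-1}=0$. Then $\G=\GSp_{2m}\ltimes U_1$. We put
\[
G=\ker\nu=\Sp_{2m}\ltimes U_1.
\]
For $1\leq i<n$, the quotient $Z_i=U_i/U_{i+1}\cong\Mat_{2m}$ is central in $U_1/U_{i+1}$, and $a_0\in\GSp_{2m}$ acts on it by
\begin{equation}\label{layer}
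a\mapsto\nu^{(1-p^i)/2}\,a_0^{(p^i)}\,a\,a_0^{-1}.
\end{equation}
This representation of $\Sp_{2m}$ is absolutely irreducible. Indeed, the Lie algebra acts by $[\xi,a]=-a\xi$, so an invariant subspace is a right ideal, and its column space is invariant under all $a_0^{(p^i)}$.

\subsection{Lattices}

For $f\neq0$ put $F_f=f^mF$, so that $\sqrt f\,F_f(u)=F(\sqrt f\,u)$.

\begin{lemma}\label{straighten}
Let $A$ be $k[x]$ or $O_v$, with fraction field $E$, and let $a_0\in\GSp_{2m}(E)$ have multiplier $f$. Let $\Lambda\subset B_n\otimes E$ be an $A$-lattice such that $F_f$ maps $\Lambda\cap B_{j+1}$ onto $\Lambda\cap B_j$ for each $j<n$. Then $a_0$ extends to an element $\gamma\in\G(E)$ with $\gamma\Lambda=(a_0(\Lambda\cap V))^n$.
\end{lemma}

\begin{proof}
Choose an $A$-linear projection $\pr'\colon\Lambda\to\Lambda\cap V$, and put $\gamma u=(a_0\pr'F_f^ju)_j$. This map is linear and satisfies $F\gamma=\gamma F_f$. It maps $\Lambda$ bijectively onto the stated lattice, because $F_f^j$ induces a bijection from $(\Lambda\cap B_{j+1})/(\Lambda\cap B_j)$ to $\Lambda\cap V$.
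\end{proof}

For $c\in\frac12\mb{Z}$, let $\Lambda_v(c)\subset B_n\otimes K_v$ be the image of $\{u\in K_v^{1/p^n}:v(u)\geq-c\}$. If $\varpi$ is a uniformizer, then $\Lambda_v(0)$ has the basis $\varpi^\alpha$, with $\alpha$ as above. A basis of $\Lambda_v(1/2)$ is obtained by dividing those with $\alpha>1/2$ by $\varpi$. For any $f\neq 0$, the lattice $\Lambda_v(v(f)/2)$ satisfies the hypothesis of the lemma. The bases just given show that on its intersection with $V$, the form $f\langle\ ,\ \rangle\,dx$ is perfect with values in $O_v\,d\varpi$.

Write $\Lambda_P=\Lambda_P(0)$ and $\Lambda'_P=\Lambda_P(1/2)$. By the lemma we may choose $t_P\in\G(K_P)$ with
\[
t_P\Lambda_P=\Lambda'_P,\qquad\nu(t_P)=P^{-1}.
\]
Since $\Lambda_P\subset\Lambda'_P\subset P^{-1}\Lambda_P$, the coordinates of $t_P^{\pm1}$ have poles of bounded order. Hence there is a power $Q$ of $p$, independent of $P$, such that
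\begin{equation}\label{depth}
t_P^{-1}\kappa\,t_P\in\G(O_P)\quad\text{for all }\kappa\in\G(O_P)\text{ with }\kappa\equiv1\bmod P^Q.
\end{equation}
For monic squarefree $f$, define
\[
t_f=\prod_{P\mid f}t_P\in\G(\mb{A}),\qquad\mc{X}=\mb{A}^\times\G(K)\backslash\G(\mb{A}).
\]

\subsection{Cohomology as a function on $\mc{X}$}\label{cohsub}

Let $N$ be as in Theorem~\ref{mainA}, with geometric generic stalk $N_0$. Let $M$ be the space of Galois invariants in $N_0\otimes_{\mb{F}_p}K^{\mathrm{sep}}$. It is an $r$-dimensional $K$-vector space with a $p$-linear operator $F$ whose image spans $M$. Its $F$-stable subspaces correspond to the Galois submodules of $N_0$ (see \cite[\S3]{miller}).

Define $v(u)$ for $u\in M\otimes K_v^{1/p^j}$ as the least valuation of a coordinate of $u$ in an $\mb{F}_p$-basis of $N_0$. Let $\mc{E}_f^{(j)}$ be the vector bundle on $\mb{P}^1$ with generic fibre $M\otimes K^{1/p^j}$ and local conditions $v(u)\geq-v(f)/2$. Then $F_f$ maps $\mc{E}_f^{(j+1)}$ bijectively onto $\mc{E}_f^{(j)}$. Put
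\[
\mc{E}_f=\mc{E}_f^{(0)},\qquad\mc{B}_{j,f}=\mc{E}_f^{(j)}/\mc{E}_f.
\]

\begin{proposition}\label{eulerformula}
The space $H^0(\mc{B}_{j,f})$ is the kernel of $F_f^j$ on $H^1(\mc{E}_f)$. If $\delta_N(f)$ denotes its dimension for $j\gg0$, then for $f\in\mc{F}_d$,
\[
\chi\bigl(\mb{P}^1_{\bar k},N\otimes L_f\bigr)=-rg+c+\delta_N(f),
\]
where $c$ depends only on $N$ and the parity of $d$. For $N=\mb{F}_p$, the pair $(H^1(\mc{E}_f),F_f)$ is $(H^1(Y_f,\mc{O}),F)$.
\end{proposition}

\begin{proof}
Under the bijection $F_f^j\colon\mc{E}_f^{(j)}\to\mc{E}_f$, the inclusion $\mc{E}_f\subset\mc{E}_f^{(j)}$ becomes the endomorphism $F_f^j$ of $\mc{E}_f$. It is injective, hence bijective, on $H^0$. This proves the first claim.

For the second we argue as in \cite{pink} and \cite[\S4]{miller}. On the \'etale site, $1-F_f$ is a surjective endomorphism of $\mc{E}_f$. Its kernel is the direct image of the generic fibre of $N\otimes L_f$, which therefore has Euler characteristic $\chi(\mc{E}_f)+\delta_N(f)$. This direct image differs from $N\otimes L_f$ only at $S$, where the dimensions of the stalks depend only on the parity of $d$. Finally, $v$ takes integer values on $M$ at places outside $S$, so $\mc{E}_f$ and $\mc{E}_1$ agree away from $\infty$. At $\infty$ the condition is $v(u)\geq d/2$. Thus $\chi(\mc{E}_f)+rg$ depends only on the parity of $d$.

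The last claim holds because $\pi_*\mc{O}_{Y_f}=\mc{O}\oplus\sqrt f\,\mc{E}_f$ when $N=\mb{F}_p$.
\end{proof}

Let $\Lambda^N_v(c)\subset M\otimes B_n\otimes K_v$ be the image of $\{u:v(u)\geq-c\}$. For $y\in\G(\mb{A})$ put $d(y)=-\sum_vv(\nu(y_v))\deg v$. Let $\mc{B}_n(y)$ be the bundle with generic fibre $M\otimes B_n$ and lattices
\[
y_P\,\Lambda^N_P(0)\ \text{ at }P,\qquad y_\infty\,\Lambda^N_\infty(-d(y)/2)\ \text{ at }\infty.
\]
For $j\leq n$, let $\mc{B}_j(y)$ be its subbundle with generic fibre $M\otimes B_j$, and put $h_j(y)=h^0(\mc{B}_j(y))$.

For $P\notin S$ the sheaf $N$ is unramified, so $\Lambda^N_P(c)=\mc{E}_{1,P}\otimes\Lambda_P(c)$. It follows that
\begin{equation}\label{bundleofpoint}
\mc{B}_j(t_f)=\mc{B}_{j,f}\qquad(f\in\mc{F}_d).
\end{equation}
It also follows that $h_j$ is right invariant under a compact open subgroup which contains $\G(O_P)$ for all $P\notin S$. Left multiplication by $\G(K)$ does not change the isomorphism class of $\mc{B}_j(y)$. A scalar idele twists it by a line bundle of degree $0$, which is trivial. So $h_j$ is a function on $\mc{X}$.

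\subsection{Reduced representatives}

\begin{proposition}\label{reduced}
Let $f$ be monic and squarefree of degree $d\geq1$. There is $\gamma_f\in\G(K)$ with $\nu(\gamma_f)=f$ such that
\begin{enumerate}
\item the component of $\gamma_ft_f$ at each prime $P$ lies in $\G(O_P)$, and
\item the element $\beta_f=x^{-\lfloor d/2\rfloor}\gamma_f$ and its inverse have coordinates of degree $O(1+a(f))$.
\end{enumerate}
In particular $\gamma_f$ has height $O(d)$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{straighten} to the $k[x]$-lattice with completions $\Lambda_P(v_P(f)/2)$, using a symplectic basis for $f\langle\ ,\ \rangle$. This gives an element $u\,a_0$ satisfying (1), with $u\in U_1(K)$. We may multiply it on the left by $G(k[x])$.

By the Birkhoff decomposition, we can arrange that $a_0$ lies in the coset $\operatorname{diag}(x^{e_1},\dots,x^{e_{2m}})\GSp_{2m}(O_\infty)$, with $e_i+e_{i+m}=d$. Since $K_\infty=k[x]+O_\infty$, we can then arrange, one layer $Z_i$ at a time, that $u\in U_1(O_\infty)$.

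Take $N=\mb{F}_p$. The element $a_0$ identifies $\mc{B}_{1,f}$ with a bundle given by $k[x]^{2m}$ and a lattice at $\infty$ within bounded distance of $\bigoplus x^{e_i-\lfloor d/2\rfloor}O_\infty$. Hence $a(f)=h^0(\mc{B}_{1,f})\geq\max|e_i-d/2|-O(1)$, which gives (2).
\end{proof}

We fix one such $\gamma_f$ for each $f$.

\section{A first bound for the $a$-number}\label{apriorisection}

The following estimate is much weaker than our final result for bounded $a$. What we need from it is the rapid decay once $a$ exceeds $d^{1/2+\varepsilon}$.

\begin{proposition}\label{apriori}
For $a\geq1$, the number of monic squarefree $f$ of degree $d$ with $a(f)\geq a$ is at most $4pd\,q^{d+1-a^2/(8p^2d)}$.
\end{proposition}

Let $D(\sum c_jx^j)=\sum c_{pj+p-1}x^j$ be the $k$-linear version of $C$. It satisfies $D(c(x^p)u)=c(x)D(u)$. Let $H$ be the space of polynomials of degree less than $g$. For $\deg f\leq d$, define $A_f\colon H\to H$ by $A_f(h)=D(f^mh)$. If $f$ is squarefree of degree $d$, this is the Cartier--Manin matrix of $Y_f$, and $\dim\ker A_f=a(f)$.

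\subsection{First-order variation}

\begin{lemma}\label{firstorder}
Let $f$ be squarefree of degree $d$, and let $h\in H$ be nonzero. The map $u\mapsto D(f^{m-1}uh)$, from polynomials of degree less than $d$ to $\coker A_f$, is surjective.
\end{lemma}

\begin{proof}
Let $e=\gcd(f,h)$, $\omega=f^{m-1}e$ and $b=d+g-\deg e$; note that $b>d$. By counting dimensions, the polynomials $uh+fh_1$ with $\deg u<d$ and $h_1\in H$ are exactly the $ew$ with $\deg w<b$. So we must show that the $D(\omega w)$ with $\deg w<b$ span $H$.

A linear functional on $H$ takes the coefficient of $x^{-1}$ after multiplying by some $\lambda=\sum_{j=1}^g\lambda_jx^{-j}$. If it kills all the $D(\omega w)$, then the coefficients of $x^{-1},\dots,x^{-b}$ in $\lambda(x^p)\omega$ vanish. Thus for some polynomial $\rho$,
\[
\deg\bigl(\lambda(x^p)-\rho/\omega\bigr)<-b-\deg\omega=-md-g.
\]
Differentiating, we find that the polynomial $f\omega\cdot(\rho/\omega)'$ has negative degree, so it is zero. Hence $\rho/\omega$ is a $p$th power. Its denominator divides $f^m$, so it is a polynomial. The inequality now gives $\deg\lambda(x^p)<-md-g\leq-pg$, and so $\lambda=0$.
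\end{proof}

\subsection{Counting along lines}

\begin{proof}[Proof of Proposition~\ref{apriori}]
We may assume $a\leq d$. Put $J=\lceil pd/a\rceil$ and $t=\lfloor a/(4pJ)\rfloor$. Call a monic squarefree $f$ of degree $d$ \emph{bad} if $a(f)\geq a$. For $\deg u<d-pt$, let
\[
\kappa(f,u)=\dim\{h\in\ker A_f:D(f^{m-1}uh)\in\im A_f\}.
\]
By Lemma~\ref{firstorder}, a nonzero $h\in\ker A_f$ satisfies this condition for a proportion at most $q^{pt-a(f)}$ of the $u$. So the mean of $q^{\kappa(f,u)}$ over $u$ is at most $2q^{pt}$, and $\kappa(f,u)\leq pt$ for at least half of the $u$. If $f$ is bad, these $u$ are nonzero.

We claim that if $\kappa(f,u)\leq pt$, then the coset $\{f+c(x^p)u:\deg c<t\}$ has fewer than $J$ bad elements. Suppose that distinct $c_1,\dots,c_J$ give bad elements $f_1,\dots,f_J$. Let $Z$ be a variable, and consider
\[
A(Z)=\sum_j\binom mjZ^j\,D(f^{m-j}u^j\,\cdot\,)\colon H[Z]_{<J}\longrightarrow H[Z]_{<J+m},
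\]
where subscripts bound the degree in $Z$. The lowest coefficient of an element of the kernel lies in the space defining $\kappa(f,u)$. So the kernel has dimension at most $Jpt$, and the cokernel has dimension at most $Jpt+mg$.

Let $\mathrm{ev}\colon H[Z]_{<J+m}\to k[x]^J$ be evaluation at $Z=c_1(x),\dots,c_J(x)$. It is injective on $H[Z]_{<J}$, so its rank is at least $Jg$. The $i$th component of $\mathrm{ev}(A(Z)h(Z))$ is $D\bigl(f_i^m\,h(c_i(x^p))\bigr)$. Here $h(c_i(x^p))$ has degree less than $g+pJt$, and $D(f_i^m\,\cdot\,)$ kills an $a$-dimensional space of such polynomials. Therefore
\[
Jg\leq J(g+pJt-a)+Jpt+mg.
\]
This gives $a\leq pJt+pt+mg/J\leq3a/4$, a contradiction. The claim follows.

For each nonzero $u$ there are $q^{d-t}$ cosets. Counting pairs $(f,u)$ shows that at most $2Jq^{d-t}$ polynomials are bad. Since $J\leq2pd/a$, the proposition follows.
\end{proof}

\section{Zariski density}\label{densitysection}

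With $Q$ as in (\ref{depth}), let $K_0=k(x^Q)$. Let $\R$ and $\R^1$ be the Weil restrictions of $\G$ and $G$ from $K$ to $K_0$. They are smooth connected groups, with $\R(K_0)=\G(K)$ and $\R(\bar K)\cong\G(\bar K[\epsilon]/\epsilon^Q)$. The coordinates on $\R$ are the coefficients of the coordinates on $\G$ in the basis $1,x,\dots,x^{Q-1}$. In this section we show that the points $\gamma_f$ do not concentrate on any proper subvariety of $\R$ of moderate degree.

\subsection{Prime factors}

We use the Tur\'an--Kubilius inequality in the following form.

\begin{lemma}\label{tk}
Let $I\subset[1,d/3]$ be an interval of integers such that $\min I\to\infty$ and $\sum_{\ell\in I}1/\ell\to\infty$ as $d\to\infty$. Choose a prime $P$ of degree in $I$ with probability proportional to $1/|P|$, and then choose $h\in\mc{F}_{d-\deg P}$ uniformly. The total variation distance between the law of $hP$ and the uniform law on $\mc{F}_d$ tends to $0$.
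\end{lemma}

\begin{proof}
Let $L=\sum_{\deg P\in I}1/|P|$, so that $L\to\infty$. Let $\omega(f)$ count the prime factors of $f$ with degree in $I$. If $e$ is a product of one or two distinct such primes, then it divides a proportion $(1+o(1))q^{-\deg e}$ of $\mc{F}_d$. So the mean of $(\omega/L-1)^2$ on $\mc{F}_d$ tends to $0$. On the other hand, $hP$ takes the value $f\in\mc{F}_d$ with probability $(1+o(1))\,\omega(f)/(L|\mc{F}_d|)$.
\end{proof}

\subsection{Rich subgroups}

Let $W=\spl_{2m}(K)$, with the adjoint action of $\G(K)$ through $a_0$. Put $J=(\dim_K(V\oplus W\oplus B_2))^2$, and fix real numbers $0<\theta_0<\dots<\theta_J<1$. In this subsection $d$ is large in terms of the $\theta_i$.

\begin{definition}\label{rich}
A subgroup $\Gamma\subset\G(K)$ is \textnormal{rich} if for each $i=1,\dots,J$ there are an integer $\ell\geq d^{\theta_{i-1}}\log d$, a monic squarefree $h$ of degree $d-\ell$, and a set $\mc{P}$ of at least $d^2$ primes of degree $\ell$ not dividing $h$, such that for all $P,P'\in\mc{P}$:
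\begin{enumerate}
\item $a(h)$ and $a(hP)$ are at most $d^{\theta_0}$, and
\item $\gamma_{hP'}\gamma_{hP}^{-1}$ belongs to $\Gamma$ and has height at most $d^{\theta_i}$.
\end{enumerate}
\end{definition}

Let $\Gamma$ be rich. Its elements of height at most $d^{\theta_i}$ generate a $K$-subalgebra $\mc{A}_i$ of $\End(V\oplus W\oplus B_2)$. By the choice of $J$, we have $\mc{A}_{i-1}=\mc{A}_i$ for some $i$. Fix such an $i$, with its data $\ell,h,\mc{P}$. Let $E_V,E_W,E_B$ be the images of $\mc{A}_i$ in $\End V$, $\End W$ and $\End B_2$.

These algebras contain the images of all the $\gamma_{hP'}\gamma_{hP}^{-1}$. They are also spanned by words of bounded length in the generators of $\mc{A}_{i-1}$, hence by elements of $\Gamma$ of height $o(\ell)$. A nonzero polynomial of degree $O(d)$ vanishes at $O(d)$ primes, and we say that a statement holds for \emph{most} $P\in\mc{P}$ if it has $O(d)$ exceptions.

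We will use the following description of $\Lambda'_P$. Let $j$ be $1$ or $2$, and let $K_j=k(s)$ with $s^{p^j}=x$. Put $T=x^{1/p^j}\otimes1-1\otimes s$. Then $B_j\otimes_KK_j$ is the quotient of $K_j[T]/T^{p^j}$ by the constants. The operator $\nabla=1\otimes d/ds$ satisfies $\nabla T^i=-iT^{i-1}$. It preserves every subspace defined over $K$, and commutes with every linear map defined over $K$. Let $B_j^+$ be the span of the $T^i$ with $i>p^j/2$. When $s$ is specialized to the $p^j$th root $s_P$ of $x$ in $k_P$, the space $B_j^+$ specializes to $(P\Lambda'_P\cap B_j)/(P\Lambda_P\cap B_j)$.

\begin{lemma}\label{irred}
A rich group acts absolutely irreducibly on $V$.
\end{lemma}

\begin{proof}
View $E_V$ as a subspace of $V^{2m}$ by taking columns, and let $\rho=\dim E_V$. The subspace $R=\gamma_{hP}^{-1}E_V$ does not depend on $P\in\mc{P}$, and it has a basis of height $O(d)$. Let $j_P$ be the length of $(R\cap{\Lambda'_P}^{2m})/(R\cap\Lambda_P^{2m})$.

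Let $w$ be a primitive polynomial Pl\"ucker vector of $\gamma_hR$. Then $w'=\gamma_{hP}\gamma_h^{-1}w$ is a Pl\"ucker vector of $E_V$. By Proposition~\ref{reduced}(1), the greatest common divisor of its entries is $P^{j_P}$. By Proposition~\ref{reduced}(2), its degree is at least $\rho\ell/2-O(d^{\theta_0})$. But a primitive Pl\"ucker vector of $E_V$ has degree $o(\ell)$. Hence $(\rho/2-j_P)\ell\leq o(\ell)$, and so $j_P\geq\rho/2$. For most $P$, the number $j_P$ equals $\dim(R_1\cap(B_1^+)^{2m})$, where $R_1=R\otimes K_1$. So this dimension is at least $\rho/2$.

For $1\leq i\leq2m$, let $X_i$ be the space of $u\in K_1^{2m}$ such that $R_1$ contains an element $T^iu+(\text{higher powers of }T)$. Applying $\nabla$ shows that $X_{2m}\subset\dots\subset X_1$. We have $\sum_i\dim X_i=\rho$ and $\sum_{i>m}\dim X_i\geq\rho/2$. Therefore all the $X_i$ equal one space $X$.

For $u\in X$ we have $T^{2m}u\in R_1$. The element $\nabla^{2m}(T^{2m}u)$ is a nonzero constant times $T\,du/ds$, plus higher powers of $T$. So $X$ is stable under $d/ds$. Descending induction on $i$ now gives $T^iX\subset R_1$ for all $i$, and hence $R_1=V\otimes X$. This is a left ideal of $\End V\otimes K_1$ containing the invertible element $\gamma_{hP}^{-1}$. Thus $E_V=\End V$.
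\end{proof}

For a vector $v$, let $\xi_v=\langle\,\cdot\,,v\rangle v\in\spl_{2m}$.

\begin{lemma}\label{transvection}
If $\Gamma$ is rich, then $\ad\xi_v\in E_W\otimes\bar K$ for some nonzero $v\in V\otimes\bar K$.
\end{lemma}

\begin{proof}
As before, $R=\Ad(\gamma_{hP})^{-1}E_W\subset W^{\dim W}$ does not depend on $P$. It has a Pl\"ucker vector $w$ with entries in $k[x]$ of degree $O(d)$.

In this proof let $s$ be a variable independent of $x$. Put $\epsilon=x-s^p$, $T=x^{1/p}-s$ and $\nabla=\partial/\partial s$; note that $\nabla\epsilon=0$. Let $T_i=T^i$ for $1\leq i\leq m$, and $T_i=\epsilon^{-1}T^i$ for $m<i\leq2m$. The form $\epsilon\langle T_i,T_j\rangle$ is a nonzero constant if $i+j=p$, and is zero otherwise. If we substitute $s=s_P\in k_P\subset O_P$, then $\epsilon$ becomes a uniformizer and the $T_i$ become a basis of $\Lambda'_P\cap V$.

The operator $\epsilon\nabla$ preserves the $k[s,\epsilon]$-span of the $T_i$. Modulo $\epsilon$ it is the linear map $\xi$ that sends $T_{m+1}$ to $-(m+1)T_m$ and kills the other $T_i$. This is an element of rank one in the symplectic Lie algebra.

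In the basis induced by the $T_i$, write $w=\epsilon^j(w_0(s)+\epsilon w_1(s)+\cdots)$ with $w_0\neq0$. The degree of $w_0$ is $O(d)$. Since $\nabla w=0$, we get $\xi w_0=0$. For most $P$ the vector $w_0(s_P)$ is nonzero. It is then the Pl\"ucker vector of the reduction of $R$ with respect to the lattice induced by $\Lambda'_P$, so this reduction is stable under $\ad\xi$. Transport this by $\gamma_{hP}$. The reduction of $E_W$ modulo $P$ is stable under left multiplication by $\ad\xi_v$ for some nonzero $v\in k_P^{2m}$. It contains $1$, so it contains $\ad\xi_v$.

The condition $\ad\xi_v\in E_W$ is a system of quadratic equations in $v$. It is obtained by wedging with a primitive Pl\"ucker vector of $E_W$, so its coefficients have degree $O(d)$. If it had no nonzero solution over $\bar K$, the quadrics would generate all forms of some bounded degree. This would be witnessed by a nonzero minor of degree $O(d)$, and would remain true modulo most $P$. That contradicts the previous paragraph.
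\end{proof}

\begin{lemma}\label{nosplit}
A rich group commutes with no $K$-linear projection of $B_2$ onto $V$.
\end{lemma}

\begin{proof}
If it did, then by Cramer's rule some projection $\varrho$ onto $V$ of height $O(d)$ would commute with $E_B$. The projection $\varrho'=\gamma_{hP}^{-1}\varrho\,\gamma_{hP}$ is then independent of $P$, and has height $O(d)$. For most $P$, both $\varrho$ and $\varrho'$ preserve $\Lambda_P\cap B_2$, and so $\varrho'$ also preserves $\Lambda'_P\cap B_2$. It follows that $\varrho'$ preserves $B_2^+$.

The space $V\otimes K_2$ is spanned by the $T^{pi}$. Take $c=(p^2+1)/2=mp+m+1$. Then $\varrho'(T^c)$ lies in the span of the $T^{pi}$ with $i>m$, and this span is stable under $\nabla$. On the other hand,
\[
\nabla^{m+1}\varrho'(T^c)=\varrho'\bigl(\pm(m+1)!\,T^{mp}\bigr)=\pm(m+1)!\,T^{mp}
\]
is not in that span. This is a contradiction.
\end{proof}

\begin{proposition}\label{dense}
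Let $\Gamma\subset\G(K)$ be a group all of whose subgroups of index at most $m!$ are rich. Then the Zariski closure of $\Gamma$ in $\R$ contains $\R^1$.
\end{proposition}

\begin{proof}
\emph{Step 1: $\Gamma$ acts absolutely irreducibly on $W$.} Let $\Omega$ be the set of nonzero $v\in V\otimes\bar K$ such that $\ad\xi_v$ lies in the $\bar K$-span of $\Ad\Gamma$. It is stable under $\Gamma$ and nonempty by Lemma~\ref{transvection}, so it spans by Lemma~\ref{irred}. Join $v,v'\in\Omega$ by an edge if $\langle v,v'\rangle\neq0$. The spans of the connected components form an orthogonal decomposition into at most $m$ symplectic subspaces, which $\Gamma$ permutes. Lemma~\ref{irred}, applied to the kernel of this permutation action, shows that $\Omega$ is connected.

Identify $\spl_{2m}$ with $\operatorname{Sym}^2V$. Then $[v^2,v'^2]$ is a nonzero constant times $\langle v,v'\rangle vv'$. So a Lie subalgebra containing $\operatorname{Sym}^2X$ and $v'^2$, with $v'$ not orthogonal to $X$, contains $\operatorname{Sym}^2(X+\bar Kv')$. By connectedness the $\xi_v$ with $v\in\Omega$ generate $\spl_{2m}(\bar K)$. Hence a $\Gamma$-invariant subspace of this simple Lie algebra is an ideal.

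\emph{Step 2: the $K_0$-span $\mc{A}$ of $\Ad\Gamma$ is $\End_KW$.} By Step 1, $K\mc{A}=\End_KW$. So the finite-dimensional $K_0$-algebra $\mc{A}$ is prime, hence simple. Its centre $K'$ is a field between $K_0$ and $K$, and $\mc{A}\otimes_{K'}K\cong\End_KW$. Suppose $K'\neq K$, so that $K'\subset K^p$.

Choose a $K$-basis of $E_W$ consisting of elements of $\Ad\Gamma$ of height $O(d)$. For most $P$ it is integral at $P$ and independent modulo $P$. For $P'\neq P$ in $\mc{P}$, the element $\Ad(\gamma_{hP'}\gamma_{hP}^{-1})$ lies in $\mc{A}\cap E_W$, so its coefficients in this basis lie in $K'$. The order of its pole at $P$ is therefore divisible by $p$. But $\gamma_{hP'}\gamma_{hP}^{-1}\in\G(O_P)t_P\G(O_P)$, so the pole is simple. Thus $K'=K$.

\emph{Step 3: the first two layers.} Let $H$ be the Zariski closure of $\Gamma\cap G(K)$ in $\R^1$. Let $H_i$ be its image in the Weil restriction of $G/U_i$. These are smooth $K_0$-groups normalized by $\Gamma$.

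The group $\Ad\Gamma$ is infinite, since otherwise all traces of elements of $\mc{A}$ would lie in $K_0$. By Step 1 it is then Zariski dense in $\PGSp_{2m}$, and so its commutator subgroup is infinite. Thus the Lie algebra of $H_1$ is a nonzero $\Gamma$-invariant $K_0$-subspace of $W$. By Step 2 it is $W$, and $H_1$ is the whole Weil restriction of $\Sp_{2m}$.

Let $\mathfrak{h}\subset W\oplus\Mat_{2m}(K)$ be the Lie algebra of $H_2$. Over $\bar K$ the group $H_2$ contains a nontrivial torus, and a torus has trivial scheme-theoretic intersection with a unipotent group. So $\mathfrak{h}\to W$ is nonzero, and by Step 2 it is surjective. By (\ref{layer}), the intersection $\mathfrak{h}\cap\Mat_{2m}(K)$ is then a right ideal, whose column space is stable under the Frobenius twist of $\Gamma$. By Lemma~\ref{irred} it is zero or everything.

Suppose it is zero. Then $\mathfrak{h}$ is the graph of an additive map $c\colon W\to\Mat_{2m}(K)$ with
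\[
c([\xi,\eta])=c(\xi)\eta-c(\eta)\xi.
\]
Conjugating by $z\in Z_1(K)$ adds $\xi\mapsto z\xi$ to $c$. So we may arrange that $c(\xi_1)=0$, where $\xi_1=\operatorname{diag}(1_m,-1_m)$. Then $c([\xi_1,\eta])=-c(\eta)\xi_1$. The eigenvalues of $\ad\xi_1$ are $0,\pm2$, and those of $\xi_1$ are $\pm1$. These sets are disjoint because $p\geq5$, so $c=0$. The normalizer of $W$ in $(\G/U_2)(K)$ is $\GSp_{2m}(K)$, which commutes with $\pr$ on $B_2$. Undoing the conjugation, we contradict Lemma~\ref{nosplit}. Hence $H_2$ is the whole Weil restriction of $G/U_2$.

\emph{Step 4: the remaining layers.} Suppose $H_i$ is everything, where $2\leq i<n$. We work with points over $\bar K$, and put $A=\bar K[\epsilon]/\epsilon^Q$. By (\ref{product}), the commutator of elements with leading terms $a\in Z_1(A)$ and $b\in Z_{i-1}(A)$ has class $a^{(p^{i-1})}b-b^{(p)}a$ in $Z_i(A)$. Taking for $a$ and $b$ the elementary matrices $e_{12}$ and $\alpha e_{23}$, we see that $H_{i+1}$ contains $Ae_{13}$. It also contains the conjugates of this group under $\Sp_{2m}(\bar K)$, and these generate $Z_i(A)$ because (\ref{layer}) is irreducible. So $H_{i+1}$ is everything. By induction $H=\R^1$.
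\end{proof}

\subsection{Non-concentration on subvarieties}

The \emph{degree} of a closed subset of $\R_{\bar K}$ is the sum of the degrees of its irreducible components in the ambient affine space. B\'ezout's inequality \cite{heintz} says that $\deg(Y\cap Y')\leq\deg Y\deg Y'$. It implies that taking an image or a preimage under a polynomial map of bounded degree multiplies the degree by $O(1)$.

\begin{theorem}\label{nonconc}
Let $0<\theta<1$. There are subsets $\mc{F}_d^\theta\subset\mc{F}_d$, of density tending to $1$, with the following property for large $d$. If $Y\subsetneq\R_{\bar K}$ is closed and of degree at most $q^{d^\theta}$, then $\gamma_f\in Y$ for at most $q^{d-d^\theta}$ elements $f\in\mc{F}_d^\theta$.
\end{theorem}

\begin{proof}
We prove by induction on $j<\dim\R$ that the statement holds, for all $\theta$, for sets $Y$ of dimension at most $j$. The case $j=-1$ is trivial.

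Given $\theta$, choose
\[
(1+\theta)/2<\theta_0<\dots<\theta_J<\theta'<1,
\]
and put $I_i=[d^{\theta_{i-1}}\log d,\ d^{\theta_i}/\log d]$. Start from the set supplied by the inductive hypothesis for $\theta'$. Let $\mc{F}_d^\theta$ consist of those of its elements $f$ that satisfy $a(f)\leq d^{\theta_0}$ and have a prime factor with degree in $I_i$ for every $i=1,\dots,J$. Its density tends to $1$ by Proposition~\ref{apriori} and Lemma~\ref{tk}.

Suppose that the statement fails for a large $d$. Passing to a component, we get an irreducible $Y$ which contains $\gamma_f$ for more than $q^{d-2d^\theta}$ elements of $\mc{F}_d^\theta$. Let $\Gamma=\{\sigma\in\G(K):\sigma Y=Y\}$.

If $\sigma\notin\Gamma$, then $Y\cap\sigma^{-1}Y$ has dimension less than $j$ and degree at most $q^{d^{\theta'}}$. So it accounts for at most $q^{d-d^{\theta'}}$ of our $f$. We discard these $f$ for each of the $q^{O(d^{\theta_J})}$ elements $\sigma\notin\Gamma$ of height at most $d^{\theta_J}$. There remains a set $\Sigma$ with $|\Sigma|\geq\frac12q^{d-2d^\theta}$ such that
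\begin{equation}\label{stabilizes}
f\in\Sigma,\quad\sigma\gamma_f\in Y,\quad\sigma\text{ of height}\leq d^{\theta_J}\quad\Longrightarrow\quad\sigma\in\Gamma.
\end{equation}

Fix $i$. For some $\ell\in I_i$ there are at least $|\Sigma|/d$ pairs $(h,P)$ with $hP\in\Sigma$ and $\deg P=\ell$. Since $2\theta_0-1>\theta$, Proposition~\ref{apriori} shows that fewer than half of them have $a(h)>d^{\theta_0}$. So some $h$ with $a(h)\leq d^{\theta_0}$ occurs with at least $q^{\ell-2d^\theta}/(4d)\geq m!\,d^2$ primes.

For two of these primes, consider $\sigma=\gamma_{hP'}\gamma_{hP}^{-1}$. By Proposition~\ref{reduced}, its coordinates have poles of bounded order at $P$ and $P'$, no other finite poles, and degree $O(d^{\theta_0})$. So its height is $O(\ell)$, which is at most $d^{\theta_i}$. By (\ref{stabilizes}), $\sigma\in\Gamma$. Sorting the primes according to cosets, we conclude that every subgroup of $\Gamma$ of index at most $m!$ is rich.

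By Proposition~\ref{dense}, $Y$ is stable under $\R^1$. Since $Y\neq\R$, the image $\nu(Y)$ lies in a hypersurface of degree $O(q^{d^\theta})$ in the Weil restriction of the affine line. This hypersurface contains $\nu(\gamma_f)=f$ for every $f\in\Sigma$. The $Q$ coordinates of a polynomial of degree at most $d$ range independently over sets of size at least $q^{d/Q-1}$. So the Schwartz--Zippel lemma gives $|\Sigma|=O(q^{d-d/Q+d^\theta})$. This is a contradiction.
\end{proof}

\section{Equidistribution}\label{equisection}

The quotients $\mc{X}$ and $G(K)\backslash G(\mb{A})$ carry invariant probability measures, by reduction theory \cite{harder} and the compactness of $U_1(K)\backslash U_1(\mb{A})$. Let $\mu$ be the measure on $\mc{X}$. For a function $\phi$ on $\mc{X}$, put
\[
\Pi\phi(y)=\int_{G(K)\backslash G(\mb{A})}\phi(y'y)\,dy',\qquad T_P\phi(y)=\int_{G(O_P)}\phi(y\kappa t_P)\,d\kappa.
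\]
The operator $\Pi$ is the orthogonal projection onto the $G(\mb{A})$-invariant functions. These are the functions of the class of $\nu(y)$ in the compact group $\mb{A}^\times/K^\times\mb{A}^{\times2}$.

\subsection{A spectral gap}

We use two standard theorems. Strong approximation \cite{prasad} says that $\Sp_{2m}(K)\Sp_{2m}(K_v)$ is dense in $\Sp_{2m}(\mb{A})$ for every $v$; the same holds for the additive group. The Howe--Moore theorem \cite{howemoore} implies that in a unitary representation of $\Sp_{2m}(K_P)$, a vector fixed by a noncompact closed subgroup is fixed by the whole group.

\begin{lemma}\label{gap}
If $\phi\in L^2(\mc{X})$ is $G(O_P)$-invariant and $\Pi\phi=0$, then $\|T_P\phi\|=O(|P|^{-1/2}\|\phi\|)$.
\end{lemma}

\begin{proof}
Put $U_0=G$. For $0\leq i<n$, let $\mc{H}_i$ be the space of $U_{i+1}(\mb{A})$-invariant functions orthogonal to the $U_i(\mb{A})$-invariant ones. These subrepresentations have orthogonal sum $\ker\Pi$. By strong approximation, $U_i(K_P)$ fixes no nonzero vector in $\mc{H}_i$. It suffices to bound $(t_P\phi,\psi)$ for $G(O_P)$-invariant unit vectors $\phi,\psi\in\mc{H}_i$.

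Since $\Sp_{2m}(O_P)$ acts transitively on Lagrangian subspaces modulo $P$, we may replace $t_P$ by an element $t$ whose image in $\GSp_{2m}$ is diagonal, with multiplier $P^{-1}$ and first $m$ entries $1,P^{-1},\dots,P^{-1}$.

If $i\geq1$, let $Z=Z_i$ and $H=\Sp_{2m}$. If $i=0$, let $Z$ be the unipotent radical of the Siegel parabolic, and $H=\GL_m$ its Levi factor. In both cases $Z$ is an absolutely irreducible representation of $H$, and $Z(K_P)$ acts on $\mc{H}_i$ without nonzero fixed vectors. Moreover $t$ acts diagonally on $Z$, with one eigenvalue of absolute value greater than $1$ and one of absolute value less than $1$. For $i\geq1$ this follows from (\ref{layer}), and for $i=0$ it holds because $m\geq2$.

Let $\mathsf{E}$ be the projection-valued spectral measure of $Z(K_P)$. It lives on $Z^\vee(K_P)\smallsetminus\{0\}$. Give $Z^\vee(K_P)$ the maximum norm, and call a vector \emph{special} if one of its coordinates has absolute value smaller than its norm. Let $\zeta$ be any nonzero vector, scaled to have norm $1$. By irreducibility, each coordinate of $\kappa\zeta$ modulo $P$ is a nonzero polynomial function of $\kappa\in H$, of bounded degree. So $\kappa\zeta$ is special for a proportion $O(1/|P|)$ of the $\kappa\in H(O_P)$. As $\phi$ and $\psi$ are $H(O_P)$-invariant, their spectral measures give mass $O(1/|P|)$ to the special vectors.

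Let $A=\{\zeta:\|t\zeta\|\leq\|\zeta\|\}$, with complement $A^c$. The expanding eigenvalue forces every vector of $A$ to be special. The contracting eigenvalue forces every vector of $tA^c$ to be special. Therefore
\[
(t\phi,\psi)=(t\,\mathsf{E}(A)\phi,\psi)+(t\phi,\mathsf{E}(tA^c)\psi)=O(|P|^{-1/2}).\qedhere
\]
\end{proof}

\subsection{An inverse sieve}

The next lemma adapts the argument of Walsh \cite{walsh}. In it, heights and primes refer to $K_0$ and $k[x^Q]$.

\begin{lemma}\label{sieve}
Fix $D\geq1$ and $\varepsilon>0$. Let $d\to\infty$, and suppose that $d\,\eta^{1/D}\to0$ and $d\,q^{-\ell}\to0$. Let $(z_h)_{h\in\Sigma}$ be a finite family of points of $K_0^D$ of height $O(d)$. For each prime $\mathfrak{p}$ of degree $\ell$, let $X_{\mathfrak{p}}$ be a set of at most $\eta q^{\ell D}$ residue classes modulo $\mathfrak{p}$. Suppose that each $z_h$ is integral at $\mathfrak{p}$, with reduction in $X_{\mathfrak{p}}$, for a proportion at least $\varepsilon$ of the $\mathfrak{p}$. Then for large $d$, a nonzero polynomial of degree at most $q^\ell$ vanishes at $z_h$ for at least half of the $h$.
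\end{lemma}

\begin{proof}
Let $R=\lceil4\eta q^{\ell D}/\varepsilon\rceil$, and choose $h,h_1,\dots,h_R\in\Sigma$ independently and uniformly. Fix $\mathfrak{p}$, and let $\varrho_c$ be the probability that $z_h$ reduces to the class $c$. The probability that $z_h$ reduces to a class in $X_{\mathfrak{p}}$ which contains no $z_{h_i}$ is
\[
\sum_{c\in X_{\mathfrak{p}}}\varrho_c(1-\varrho_c)^R\leq|X_{\mathfrak{p}}|/R\leq\varepsilon/4.
\]
By Markov's inequality we can fix $h_1,\dots,h_R$ so that at least half of the $h$ have the following property: for a proportion at least $\varepsilon/2$ of the $\mathfrak{p}$, the point $z_h$ is congruent to some $z_{h_i}$.

Choose $b=O(R^{1/D})$ so that there are at least $2R$ monomials of degree at most $b$. Then $bd=o(q^\ell)$. Counting linear equations over $k$ gives a nonzero polynomial $\Phi$ of degree at most $b$, with coefficients in $k[x^Q]$ of degree $O(bd)$, which vanishes at every $z_{h_i}$. For $h$ as above, $\Phi(z_h)$ has height $O(bd)$, and it vanishes at primes of total degree at least $(\varepsilon/2-o(1))q^\ell$. So it is zero.
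\end{proof}

\subsection{The equidistribution theorem}

\begin{theorem}\label{equi}
Let $\phi$ be a bounded function on $\mc{X}$, right invariant under a compact open subgroup $\mc{K}\subset\G(\mb{A})$. Then
\[
\lim_{d\to\infty}\frac1{|\mc{F}_d|}\sum_{f\in\mc{F}_d}\bigl(\phi(t_f)-\Pi\phi(t_f)\bigr)=0.
\]
\end{theorem}

\begin{proof}
We may assume that $\phi$ is real, $|\phi|\leq1$ and $\Pi\phi=0$. We may also assume that $\mc{K}=\prod\mc{K}_v$ with $\mc{K}_v\subset\G(O_v)$.

Apply Lemma~\ref{tk} twice, to detach a prime of degree $\ell\in[d^{0.1},d^{0.2}]$ and a prime $P'$ of degree $\ell'\in[d^{0.7},d^{0.8}]$. Put $e=d-\ell-\ell'$ and $\tau=\lceil d^{0.1}\rceil$. A mean over all primes of degree $\ell$ is a mean of means over $\tau$-element subsets. So fix distinct primes $P_1,\dots,P_\tau$ of degree $\ell$, fix $\varepsilon>0$, and put
\[
E=\Bigl\{y\in\mc{X}:\Bigl|\frac1\tau\sum_i\phi(yt_{P_i})\Bigr|>2\varepsilon\Bigr\}.
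\]
It suffices to prove the following, uniformly in $\ell$, $\ell'$ and the $P_i$:
\begin{equation}\label{goal}
t_ht_{P'}\in E\ \text{ for a proportion $o(1)$ of the pairs }h\in\mc{F}_e,\ \deg P'=\ell'.
\end{equation}
By (\ref{depth}), $E$ is invariant under the subgroup $\mc{K}_1\subset\mc{K}$ of elements congruent to $1$ modulo every $P_i^Q$. Its index is $q^{O(d^{0.3})}$.

\emph{Step 1: $E$ is small on every $G(\mb{A})$-orbit.} Let $E_i=\{|T_{P_i}\phi|>\varepsilon\}$. By Lemma~\ref{gap}, $\mu(E_i)=O(q^{-\ell})$. The function $\Pi1_{E_i}$ has mean $\mu(E_i)$. It factors through $\mb{A}^\times/K^\times\mb{A}^{\times2}\prod_{v\neq P_i}\nu(\mc{K}_v)$, a group of bounded order. So it is $O(q^{-\ell})$ everywhere.

For $\kappa$ uniform in $\prod_iG(O_{P_i})$, the variables $\phi(y\kappa t_{P_i})$ are independent, with means $T_{P_i}\phi(y)$. If $y$ lies in no $E_i$, Hoeffding's inequality shows that $y\kappa\in E$ with probability at most $2e^{-\varepsilon^2\tau/2}$. Hence, everywhere on $\mc{X}$,
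\[
\Pi1_E\leq2e^{-\varepsilon^2\tau/2}+O(\tau q^{-\ell})\leq\exp(-d^{0.09}).
\]

\emph{Step 2: few Hecke neighbours lie in $E$.} Call $y\in\G(\mb{A})$ \emph{low} if $y_P\in\G(O_P)$ for every $P$ and the coordinates of $y_\infty^{\pm1}$ have degree $O(d^{0.6})$. We claim that
\begin{equation}\label{fewneighbours}
T_{P'}1_E(y)\leq2\exp(-d^{0.09})\qquad\text{for all low }y.
\end{equation}
The function $T_{P'}(1_E-\Pi1_E)$ has $L^2$-norm $O(q^{-\ell'/2})$ by Lemma~\ref{gap}. It is invariant under the subgroup $\mc{K}_2$ of index $2$ in $\mc{K}_1$ whose component at $P'$ is $O_{P'}^\times G(O_{P'})$. An element of $\G(K)/K^\times$ which stabilizes $y\mc{K}_2$ modulo scalars has a representative in $\G(k[x])$ with coordinates of degree $O(d^{0.6})$. So this stabilizer has order $q^{O(d^{0.6})}$, and the image of $y\mc{K}_2$ in $\mc{X}$ has measure at least $q^{-O(d^{0.6})}$. The value of our function at $y$ is thus at most $q^{-\ell'/2+O(d^{0.6})}$. With Step 1, this proves (\ref{fewneighbours}).

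\emph{Step 3: the sieve.} Suppose (\ref{goal}) fails along a sequence of $d$. Then there is $\varepsilon_1>0$ such that a proportion at least $\varepsilon_1$ of the $h\in\mc{F}_e$ have the following property: $P'\nmid h$ and $t_ht_{P'}\in E$ for a proportion at least $\varepsilon_1$ of the $P'$. By Proposition~\ref{apriori} and Theorem~\ref{nonconc}, we may also require that $a(h)\leq d^{0.6}$ and $h\in\mc{F}_e^{0.9}$.

The point $t_h\in\mc{X}$ is represented by the low element $y_h$ with component $\beta_h$ at $\infty$ and finite part $\gamma_ht_h$. The low elements meet only $q^{O(d^{0.6})}$ cosets $y\mc{K}_1$. So there is a set $\Sigma$ of at least $q^{e-O(d^{0.6})}$ of our $h$ for which the $y_h$ lie in a single coset $y\mc{K}_1$. Choose $y$ to have trivial components at the primes of degree $\ell'$.

Let $h\in\Sigma$ and $P'\nmid h$, and view $\gamma_h$ as an element $\kappa$ of $\G(O_{P'})$. Then $t_ht_{P'}\in E$ if and only if $y\kappa t_{P'}\in E$. By (\ref{depth}), this condition depends only on $\kappa$ modulo $P'^Q$. By (\ref{fewneighbours}), applied on each coset of $G(O_{P'})$, it holds for a proportion at most $2\exp(-d^{0.09})$ of the group $\G(O_{P'}/P'^Q)$. That group has order $O(q^{\ell'D})$, where $D=\dim\R$.

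Choose $D$ algebraically independent coordinates on $\R$, and let $z_h\in K_0^D$ be their values at $\gamma_h$. The elements $P'^Q$ are exactly the primes of degree $\ell'$ of $k[x^Q]$. So Lemma~\ref{sieve} applies with $\eta=O(\exp(-d^{0.09}))$. It gives a proper closed subset of $\R$, of degree $O(q^{d^{0.8}})$, which contains $\gamma_h$ for half of the $h\in\Sigma$. This contradicts Theorem~\ref{nonconc} with $\theta=0.9$.
\end{proof}

\section{The limit laws}\label{lawsection}

We now let $n$ vary. The group $G$ for a smaller $n$ is a quotient of the group for a larger $n$, and the quotient map preserves the invariant probability measures. So the laws below are compatible as $n$ grows.

\subsection{Arbitrary sheaves}\label{generalsub}

Let $\phi$ be a bounded function of $(h_1,\dots,h_n)$, in the notation of subsection~\ref{cohsub}. The idele $f\nu(t_f)$ is a unit outside $S$. So $\Pi\phi(t_f)$ depends only on the classes of $f$ modulo squares at the places of $S$. These classes are given by the parity of $d$ and by finitely many Legendre symbols. The symbols equidistribute on $\mc{F}_d$: for a nontrivial product $\psi$ of them, the sums $\sum_{f\in\mc{F}_d}\psi(f)$ have generating function $L(u,\psi)/L(u^2,\psi^2)$, which is holomorphic for $|u|<1$.

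Theorem~\ref{equi} and (\ref{bundleofpoint}) therefore give the following.

\begin{proposition}\label{finitelevel}
As $d\to\infty$ with fixed parity, the law of $(h^0(\mc{B}_{j,f}))_{j\leq n}$ converges. The limit is the average, over a finite set of squarefree polynomials $f_0$ independent of $n$, of the law of $(h_j(yt_{f_0}))_{j\leq n}$ for Haar-random $y\in G(K)\backslash G(\mb{A})$.
\end{proposition}

It remains to show that no mass is lost as $n\to\infty$. Fix $f_0$, and write $\mc{B}_j=\mc{B}_j(yt_{f_0})$ and $F_0=F_{f_0}$. The lattices of $\mc{B}_n$ are $y_v\Lambda^N_v(v(f_0)/2)$. Since $y$ commutes with $F_0$, there are exact sequences
\[
0\to\mc{B}_1\to\mc{B}_{j+1}\xrightarrow{F_0}\mc{B}_j\to0.
\]
Let $o_j\colon H^0(\mc{B}_j)\to H^1(\mc{B}_1)$ be the connecting map; it extends $o_{j-1}$. We have $\chi(\mc{B}_1)=0$, because this holds for $y=1$ and $y$ has determinant $1$ on $V$. Hence
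\[
\alpha_j:=h^0(\mc{B}_j)-h^0(\mc{B}_{j-1})=\dim\coker o_{j-1}=\dim F_0^{j-1}H^0(\mc{B}_j).
\]
The images of the $o_j$ increase with $j$, and the spaces $F_0^{j-1}H^0(\mc{B}_j)\subset H^0(\mc{B}_1)$ decrease. The bundle $\mc{B}_j$ depends only on $y$ modulo $U_j$.

\begin{lemma}\label{drop}
Suppose that the Galois module $N_0$ is irreducible. Conditionally on $y$ modulo $U_j$, if $\alpha_j>0$, then $\alpha_{j+r}<\alpha_j$ with probability at least $1-1/q$. Consequently $\Pr(\alpha_n>0)\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Choose a nonzero $w\in F_0^{j-1}H^0(\mc{B}_j)\subset M\otimes V$. Choose also a nonzero functional on $H^1(\mc{B}_1)$ which kills $\im o_{j-1}$. By Serre duality it is the sum of residues against $\lambda\,dx$, for a nonzero $\lambda\in M^\vee\otimes V^\vee$.

Let $F$ act on $M^\vee$ by duality and on $V^\vee=K^{2m}$ coordinatewise. By irreducibility, any $r$ consecutive $F$-iterates of a nonzero vector span $M^\vee$. So for some $i$ with $j\leq i<j+r$, the contraction of $F^i\lambda$ with $w$ over $M$ is a nonzero element of $V^\vee\otimes V$.

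Now condition on $y$ modulo $U_i$. If $\alpha_i<\alpha_j$, there is nothing to prove. Otherwise $\lambda$ kills $\im o_{i-1}$, and $w=F_0^{i-1}u$ for some $u\in H^0(\mc{B}_i)$. Modulo $U_{i+1}$ we have $y=zy_0$, where $y_0$ is fixed and $z\in Z_i(K)\backslash Z_i(\mb{A})$ is uniform. Let $A$ be the matrix of $z$.

Let $(e_l)$ be a basis of $M$. Write $\lambda=\sum e_l^\vee\otimes\lambda_l$, and let $\tilde u=\sum e_l\otimes u_l\in M\otimes B_{i+1}$ satisfy $F_0\tilde u=u$. The class $o_i(u)$ is represented by the adele of differences between $\tilde u$ and local integral lifts of $u$. Replacing $y_0$ by $zy_0$ changes those lifts by
\[
(z-1)\tilde u=\sum_le_l\otimes C^i(A\,F^iu_l).
\]
So $\lambda(o_i(u))$ changes, up to sign, by the $p^i$th root of
\[
\sum_v\Res_v\Bigl(\sum_l\lambda_l^{(p^i)}\,A\,F^iu_l\Bigr)dx.
\]
The tensor $\sum_l\lambda_l^{(p^i)}\otimes F^iu_l$ is a nonzero scalar multiple of the contraction above. Hence $\lambda(o_i(u))$ is uniformly distributed in $k$. Whenever it is nonzero, $\alpha_{i+1}<\alpha_i$. The last assertion follows because $\alpha_1$ is finite.
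\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainA}]
By Proposition~\ref{eulerformula} we must show that $\delta_N(f)$ converges in distribution.

Suppose first that $N_0$ is irreducible. If $h^0(\mc{B}_{n,f})=h^0(\mc{B}_{n-1,f})$, then this number is $\delta_N(f)$. So Proposition~\ref{finitelevel} and Lemma~\ref{drop} show that the laws of $\delta_N(f)$ form a tight family.

A general $N$ has a finite filtration whose quotients are lisse outside $S$ and have irreducible or zero generic stalk. The Euler characteristic is additive, so tightness holds for every $N$.

Finally, $\delta_N(f)=h^0(\mc{B}_{n,f})$ whenever $\delta_N(f)\leq n$. By tightness, the probability that this equality fails tends to $0$ as $n\to\infty$, uniformly in $d$. Convergence now follows from Proposition~\ref{finitelevel}.
\end{proof}

\subsection{Hyperelliptic curves}

\begin{proof}[Proof of Theorem~\ref{mainB}]
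Take $N=\mb{F}_p$ and $S=\{\infty\}$, so that $f_0$ is $1$ or $x$ according to the parity of $d$. We first move the lattices of $\mc{B}_{n,f_0}$ by $\gamma_{f_0}$, with $\gamma_1=1$. At each prime we obtain $\Lambda_P$. At $\infty$ we obtain a lattice satisfying the hypothesis of Lemma~\ref{straighten} for the operator $F$, on whose first layer $\langle\ ,\ \rangle$ is perfect with values in $x^{-2}O_\infty$. By that lemma, an element of $G(K_\infty)$ carries it to $(x^{-1}O_\infty^{2m})^n$. Haar measure is preserved under conjugation by $\gamma_{f_0}$ and under right translation. Hence for both parities, by strong approximation, $\mc{B}_n$ has the law of the bundle glued from
\[
(k[x]^{2m})^n\quad\text{and}\quad y\,(x^{-1}O_\infty^{2m})^n,
\]
where $y$ is Haar-random in $G(k[x])\backslash G(K_\infty)$.

Write $y=u\,a_0$ with $u\in U_1(K_\infty)$. The element $a_0$ defines a symplectic bundle $E_\lambda$, with probability proportional to $1/|\Aut E_\lambda|$. The mass formula \cite{harder} states that
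\[
\sum_\lambda\frac1{|\Aut E_\lambda|}=q^{-m(2m+1)}\prod_{i=1}^m\frac1{(1-q^{-2i})(1-q^{1-2i})}.
\]
Since $|\Sp_{2m}(k)|=q^{m(2m+1)}\prod_{i=1}^m(1-q^{-2i})$, the probability of $\lambda$ is $w(\lambda)$. Given $\lambda$, we may take $a_0\,x^{-1}O_\infty^{2m}=\bigoplus_lx^{b_l}O_\infty$, and $u$ is Haar-random in $U_1(k[x])\backslash U_1(K_\infty)$. The compact group of elements whose matrices $a_1,a_2,\dots$ have entries in $x^{-1}O_\infty$ is a fundamental domain. So $u^{-1}=(1,A_1,A_2,\dots)$ with independent Haar-random $A_i$. By (\ref{action}), $H^0(\mc{B}_j)=\Nil_j$. Part (1), and the first sentence of part (2), now follow from Proposition~\ref{finitelevel} and Lemma~\ref{drop}.

For the formula, note that $\alpha_1=|\lambda|$, so only those $\lambda$ with $|\lambda|\leq p$ contribute modulo $z^{p+1}$. For these, every $b_l$ is less than $p$. The space $H^0(\mc{B}_1)$ has a basis consisting of the monomials $x^i$ in position $l$ with $0\leq i\leq b_l$. The space $H^1(\mc{B}_1)$ has a basis consisting of the monomials $x^{-i'}$ in position $l$ with $b_l<-i'<0$. Up to sign,
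\[
o_j(v_0,\dots,v_{j-1})=\sum_{i=1}^jC^i(A_iv_{i-1}).
\]
For a Laurent series $a$, the coefficient of $x^{-i'}$ in $C^j(ax^i)$ is the $p^j$th root of the coefficient of $x^{-p^j(i'-1)-1-i}$ in $a$. These exponents are negative and distinct for $i'\geq1$ and $0\leq i<p$. So $v\mapsto C^j(A_jv)$ is a uniformly random $p^{-j}$-linear map $H^0(\mc{B}_1)\to H^1(\mc{B}_1)$.

Given $A_1,\dots,A_{j-1}$, the map $\Nil_j/\Nil_{j-1}\to\coker o_{j-1}$ induced by $o_j$ is therefore uniformly random. In other words, $\alpha_{j+1}$ is the corank of a uniform $\alpha_j\times\alpha_j$ matrix over $k$. This is the Markov chain that governs elementary divisors \cite{evans}. Indeed, taking Schur complements shows that $\sum_{j\geq2}\alpha_j$ has the law of the valuation of the determinant of a Haar-random $\alpha_1\times\alpha_1$ matrix over $k[[T]]$. Exposing the columns one at a time shows that the generating function of this valuation is $\prod_{i=1}^{\alpha_1}(1-q^{-i})/(1-q^{-i}z)$. This gives the formula.
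\end{proof}

\begin{corollary}\label{eo}
With $f$ as in Theorem~\ref{mainB}, the isomorphism class over $\bar k$ of the local-local part of $\operatorname{Jac}(Y_f)[p]$ converges in distribution.
\end{corollary}

\begin{proof}
By \cite[\S2]{moonen}, the $p$-torsion of the Jacobian is determined by its Hasse--Witt triple. This consists of $H^1(Y_f,\mc{O})$, its Frobenius $F$, and the semilinear bijection $\ker F\to(\coker F)^\vee$ induced by Frobenius on de Rham cohomology. The local-local part corresponds to the nilpotent part of the triple.

If $\delta(f)<n$, the nilpotent part is $H^0(\mc{B}_{n-1,f})$ with the operator $F_f$. Its projection to $\coker F=H^1(\mc{B}_{1,f})$ is the connecting map $o_{n-1}$. The bijection sends $u\in H^0(\mc{B}_{1,f})$ to the form $\pm d((\sqrt f\,u)^p)$. Up to a fixed constant and a $p$th power, it is thus the duality between $H^0(\mc{B}_{1,f})$ and $H^1(\mc{B}_{1,f})$ given by $f\langle\ ,\ \rangle\,dx$.

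The same data are defined for every $\mc{B}_n(y)$, if $f$ is replaced by a generator of the fractional ideal $\nu(y)^{-1}$ of $k[x]$. Their isomorphism class over $\bar k$ is a function on $\mc{X}$, invariant under a compact open subgroup. Apply Theorem~\ref{equi} and let $n\to\infty$. The previous proof shows that the limit is the same for both parities.
\end{proof}

\subsection{Examples}

Let $m_j$ be the number of parts of $\lambda$ equal to $j$. Then
\[
|\Aut E_\lambda|=|\Sp_{2m_0}(k)|\,\prod_{j\geq1}|\GL_{m_j}(k)|\,\prod_{c}q^{c+1},
\]
where $c$ runs, with multiplicity, over the positive numbers among $2\lambda_i$ and $\lambda_i\pm\lambda_j$ $(i<j)$.

\begin{example}
The term $\lambda=0$ gives the limiting probability that $Y_f$ is ordinary, that is, that (\ref{millerbound}) is an equality for $L_f$:
\[
\pi_0=\prod_{i=1}^{(p-1)/2}(1-q^{1-2i}).
\]
The model of \cite{cezb} predicts the same product taken over all $i\geq1$. The product stops at $(p-1)/2$ because the relevant symplectic group is $\Sp_{p-1}$, whatever the genus.
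\end{example}

\begin{example}
The terms $\lambda=(1)$, $(2)$ and $(1,1)$ give
\[
\pi_1=\pi_0\,(1-q^{1-p})\,q^{-1},\qquad\pi_2=\pi_0\,(1-q^{1-p})\,(q^{-2}+q^{-3}-q^{-p-2}).
\]
Over $\mb{F}_5$, a hyperelliptic curve of genus $g\to\infty$ thus has $p$-rank $g$, $g-1$ and $g-2$ with limiting probabilities $0.7936$, $0.1584\ldots$ and $0.0380\ldots$ respectively.
\end{example}

\end{document}
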